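\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmn}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\dot{\mathbb{R}}^n}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Lens rigidity for $C^{1,1}$ metrics and short range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in dimension $n\geq3$, a compact manifold with a $C^{1,1}$ Riemannian metric, strictly convex boundary and a strictly convex function is determined by its lens data. We also prove the local version at a strictly convex boundary point. This is the weakest H\"older regularity for which lens data are always defined. We then show that a short range $C^2$ potential on $\R^n$, $n\geq3$, is determined by its classical scattering map at one sufficiently large energy, with no assumption of compact support or symmetry.

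At this regularity the pseudodifferential treatment of the normal operator is unavailable. We keep the exponential weight, the semiclassical foliation scaling and the principle of gauge fixing used by Jia and Vasy for the tensorial X-ray transform, and replace the parametrix by a compactness argument for the transport equation.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected $n$-dimensional Riemannian manifold whose boundary is smooth and strictly convex, i.e.\ has positive second fundamental form. For an inward pointing unit vector $v$ at $\partial M$, let $\gamma_v$ be the geodesic with initial velocity $v$, and let $\ell(v)$ be its exit time. The \emph{lens data} of $g$ are the map
\begin{equation}\label{lens}
v\mapsto\big(\dot\gamma_v(\ell(v)),\ell(v)\big),
\end{equation}
defined where $\ell(v)<\infty$. Suppose $(\hat M,\hat g)$ is a second such manifold, with the same boundary and the same induced metric on it. For $x\in\partial M$ let $A_x:T_xM\to T_x\hat M$ be the isometry which is the identity on $T_x\partial M$ and matches the inward normals. We always compare lens data through this identification.

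The lens rigidity problem asks whether \eqref{lens} determines $(M,g)$ up to an isometry fixing the boundary. It is the geometric form of travel time tomography, and its linearization is the X-ray transform on symmetric 2-tensors. For simple metrics it is equivalent to Michel's boundary rigidity problem \cite{Michel}, which was solved for surfaces by Pestov and Uhlmann \cite{PU}, and for metrics $C^2$-close to a flat one by Burago and Ivanov \cite{BI}. Uhlmann and Vasy \cite{UV} showed how to invert the X-ray transform layer by layer along a convex foliation. This led to the following result, in which a function is called strictly convex if its Hessian is positive definite.

\begin{thm}[Stefanov, Uhlmann and Vasy, \cite{SUV2}]\label{thm:SUV}
Let $n\geq3$. Among smooth metrics with strictly convex boundary, the lens data near $S_{x_0}\partial M$ determine the metric near $x_0\in\partial M$, up to isometry. A metric admitting a strictly convex function is determined everywhere by its full lens data, up to isometry.
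\end{thm}

The lens data make sense as soon as the Christoffel symbols are Lipschitz, that is, for $g\in C^{1,1}$. For $g\in C^{1,s}$ with $s<1$, geodesics need not be determined by their initial velocities \cite{Hartman}. It is thus natural to ask whether Theorem~\ref{thm:SUV} holds for $C^{1,1}$ metrics. Its proof needs many derivatives. It inverts, by pseudodifferential methods, an X-ray transform whose weight contains the differential of the geodesic flow, and for a $C^{1,1}$ metric this weight is merely bounded. Earlier work near this regularity deals with the linear problem on simple manifolds; see Ilmavirta and Kykk\"anen \cite{IK1,IK2} and Kirkkopelto, Manu and Salo \cite{KMS}.

Our starting point is the semiclassical version of the layer stripping method, due to Vasy \cite{Vasy}. It was carried to asymptotically conic ends by Vasy and Zachos \cite{VZ}. Jia and Vasy then treated tensors, adapting the weighted gauge of \cite{SUV1}.

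\begin{thm}[Jia and Vasy, \cite{JV}]\label{thm:JV}
Consider a smooth asymptotically conic manifold of dimension $n\geq3$ whose cross section has no conjugate points within distance $\pi/2$. In a collar of infinity, one forms and 2-tensors with sufficiently fast Gaussian decay which satisfy a weighted solenoidal gauge condition are determined by their integrals over the geodesics staying in the collar.
\end{thm}

The idea behind Theorem~\ref{thm:JV} has three parts. One conjugates by a weight $e^{\phi/h}$, where $\phi$ has convex level sets. One works at scale $h$ across these level sets and $h^{1/2}$ along them, so that geodesics become parabolas as $h\to0$. Finally, one removes the potential tensors by a gauge condition adapted to this scaling, and checks ellipticity both at fiber infinity and at finite points. We show that this scheme can be run on the transport equation in $L^2$, without any normal operator. It then tolerates Lipschitz coefficients and Lipschitz nonlinearities. Our main theorem is the following.

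\begin{thm}\label{thm:main}
Let $n\geq3$, and let $(M,g)$ and $(\hat M,\hat g)$ be as above, with $g,\hat g\in C^{1,1}$.
\begin{enumerate}
\item[(i)] If the lens data agree for the inward vectors near $S_{x_0}\partial M$, then neighborhoods of $x_0$ in $M$ and in $\hat M$ are isometric by a map fixing the boundary.
\item[(ii)] If all the lens data agree and $(M,g)$ has a strictly convex $C^2$ function, then there is an isometry $M\to\hat M$ fixing the boundary.
\end{enumerate}
The isometries are $C^{2,1}$ diffeomorphisms.
\end{thm}

\begin{rmk}
Suppose that in both manifolds any two boundary points are joined by exactly one geodesic, and that it is shortest. By the first variation formula, the boundary distance function then determines the lens data, as in \cite{Michel}. So (ii) gives boundary rigidity for such $C^{1,1}$ metrics when $g$ has a strictly convex function. This does not settle Michel's conjecture, since simple manifolds need not have such a function \cite{Amar,Lam}.
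\end{rmk}

The same method solves a problem on a Euclidean end. Consider Newton's equation $\ddot x=-\nabla V(x)$ on $\R^n$, with $V\in C^2$ of short range:
\begin{equation}\label{short}
|\partial^\nu V(x)|\leq C\la x\ra^{-\alpha-|\nu|},\qquad |\nu|\leq2,\quad\alpha>1.
\end{equation}
Each free trajectory $x_-+tp_-$ with $p_-\neq0$ is the asymptote, as $t\to-\infty$, of exactly one solution \cite{Simon}. If this solution escapes as $t\to+\infty$, it has an asymptote $x_++tp_+$. The \emph{scattering map at energy $E>0$} is
\[
S_{V,E}:(x_-,p_-)\mapsto(x_+,p_+),\qquad |p_-|^2=2E.
\]
Novikov \cite{Novikov} proved that $S_{V,E}$, for one large $E$, determines a compactly supported $V$. Jollivet \cite{Jollivet} extended this to potentials which are spherically symmetric near infinity. The question for the full class \eqref{short} goes back to \cite{Novikov}, and to our knowledge it has remained open. Besides the low regularity, there are two difficulties. The decay is far slower than in Theorem~\ref{thm:JV}. Also, arbitrarily small perturbations of Euclidean space have conjugate points \cite{GMT}, which the linear theory of \cite{GLT} excludes.

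\begin{thm}\label{thm:Newton}
Let $n\geq3$, and let $V,\hat V\in C^2(\R^n)$ satisfy \eqref{short}. Let $E>0$ and $r_0\geq0$, and suppose that
\begin{equation}\label{virial}
E>V(x)\quad\text{and}\quad 2(E-V(x))>x\cdot\nabla V(x)\qquad\text{for }|x|>r_0.
\end{equation}
If $S_{V,E}=S_{\hat V,E}$, then $V=\hat V$ for $|x|>r_0$. In particular, $S_{V,E}$ determines $V$ near infinity for every $E>0$, and on all of $\R^n$ if $E>\sup(|V|+\frac12|x||\nabla V|)$.
\end{thm}

Nothing beyond \eqref{short} is required of $\hat V$. Thus, taking $V=0$, no nonzero short range potential has trivial scattering at even one energy. Neither theorem covers $n=2$, and the proofs give no stability estimate.

The paper is arranged as follows. Section~\ref{sec:average} introduces the gauge condition and proves an averaging estimate for transport equations whose source is an unknown tensor. Section~\ref{sec:model} introduces the semiclassical foliation scaling and proves the counterparts of the two ellipticity statements of \cite{JV}. Section~\ref{sec:nonlinear} deduces a nonlinear unique continuation result and Theorem~\ref{thm:main}. Section~\ref{sec:end} treats the Euclidean end and proves Theorem~\ref{thm:Newton}.

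\section{The transport equation with Lipschitz coefficients}\label{sec:average}

\subsection{Sprays and the gauge condition}
Let $\Omega\subset\R^n$ be open and let $\Rd=\R^n\setminus\{0\}$. A \emph{spray} on $\Omega$ is a vector field
\[
X=p\cdot\partial_x-\Gamma_x(p,p)\cdot\partial_p
\]
on $\Omega\times\Rd$, where $\Gamma_x$ is a symmetric bilinear map which is locally Lipschitz in $x$. Its flow $\Phi_t$ is locally bi-Lipschitz. For $u\in L^2_\loc$ we set $Xu=\dv(uX)-u\dv X$. This is the derivative along the flow whenever $u$ is locally bounded and locally uniformly Lipschitz along orbits. We write $X_j\to X$ if the coefficients $\Gamma_j$ converge in $W^{1,\infty}_\loc$. Here the $X_j$ need only be defined on domains exhausting $\Omega$.

Let $\Pol_k$ denote the homogeneous polynomials of degree $k$ in $p$, with $\Pol_{-1}=\{0\}$. We allow their coefficients to be distributions in $x$, so elements of $\Pol_k$ are symmetric $k$-tensors. On those with $L^2_\loc$ coefficients, $X$ acts as the symmetric differential and takes values in $\Pol_{k+1}$.

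We study the equation
\begin{equation}\label{transport}
Xu=f+G,\qquad f\in\Pol_{k+1},
\end{equation}
where $u,G\in L^2_\loc$ are real and positively homogeneous in $p$ of degrees $k\geq-1$ and $k+1$. Adding an element of $\Pol_k$ to $u$ changes $f$ by a potential tensor. We remove this freedom by the gauge condition
\begin{equation}\label{gauge}
\int_{\Sp}u(x,p)\,p^\nu\,dS(p)=0,\qquad|\nu|=k,
\end{equation}
which is empty for $k=-1$. For $K\subset\Omega$ we write $\|u\|_K$ for the norm in $L^2(K\times\Sp)$.

For $\theta\in C_c^\infty(\Rd)$ let $u_\theta=\int u\theta\,dp$. Testing \eqref{transport} against $\theta$ gives
\begin{equation}\label{moment}
f_\theta=\dv_xu_{p\theta}+\int u\,\dv_p\big(\theta\,\Gamma_x(p,p)\big)\,dp-G_\theta .
\end{equation}

We use two standard facts about a bounded Lipschitz vector field $Y$ on a Euclidean space. The first is the commutator estimate of Calder\'on and Coifman--Meyer \cite{CM}. For a pseudodifferential operator $A$ with symbol in $S^0_{1,0}$,
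\begin{equation}\label{Calderon}
\|[A,Y]\|_{L^2\to L^2}\leq C\|Y\|_{W^{1,\infty}},
\end{equation}
where $C$ depends on finitely many seminorms of the symbol. The second is Friedrichs' lemma, see \cite{DL}. If $u\in L^2_\loc$ and $\varrho_\epsilon$ is a standard mollifier, then $Y(u*\varrho_\epsilon)-(Yu)*\varrho_\epsilon\to0$ in $L^2_\loc$.

\subsection{The averaging estimate}
The gauge condition enters through the next lemma. Let $U=\{1<|p|<2\}$, and fix a nonzero radial function $\kappa\geq0$ in $C_c^\infty(U)$.

\begin{lmn}\label{lmn:dense}
Let $\theta_0\in C_c^\infty(U)$, $\omega\in\Sp$ and $\delta>0$. There are a constant coefficient polynomial $q\in\Pol_k$ and functions $\theta,r\in C_c^\infty(U)$ such that
\[
\theta_0=(\omega\cdot p)\theta+\kappa q+r,\qquad\theta\perp\Pol_{k+1},\qquad\|r\|_{L^2}<\delta.
\]
\end{lmn}

\begin{proof}
Let $v\in L^2(U)$ be orthogonal to all such $(\omega\cdot p)\theta$ and $\kappa q$. Then $(\omega\cdot p)v\in\Pol_{k+1}$. Since $v$ is square integrable near the hyperplane $\omega\cdot p=0$, this polynomial vanishes on the hyperplane. So $v\in\Pol_k$, and $v\perp\kappa v$ gives $v=0$.
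\end{proof}

Let $(\xi,\eta)$ be dual to $(x,p)$. With $\hat v$ the unitary Fourier transform, set
\[
\|v\|_*^2=\int\la\xi\ra\la\eta\ra^{-3/2}|\hat v|^2\,d\xi\,d\eta.
\]
The following is a velocity averaging estimate \cite{GLPS}, and we prove it by the commutator method of \cite{AL,JLT}. Its main feature is that $f$ does not appear on the right side.

\begin{prop}\label{prop:average}
Let $K\subset\Omega$ be compact. Let $\chi(x,p)$ and $\chi_1(x)$ be test functions supported over the interior of $K$, with $p\neq0$ on $\supp\chi$. If \eqref{transport} and \eqref{gauge} hold and $f=\sum f_\nu p^\nu$, then
\[
\|\chi u\|_*+\sum_\nu\|\chi_1f_\nu\|_{H^{-1/2}}\leq C(\|u\|_K+\|G\|_K).
\]
The constant is uniform for $\Gamma$ in bounded sets of $W^{1,\infty}_\loc(\Omega)$.
\end{prop}

\begin{proof}
Put $\mathcal M=\|u\|_K+\|G\|_K$. Multiplication by a cutoff in $x$ preserves the hypotheses, with a new $G$. So we may assume that $u,f,G$ are supported over the interior of $K$. Let $\chi_0\in C_c^\infty(\Rd)$ equal $1$ on $U$ and on the $p$-projection of $\supp\chi$, and let $v=\chi_0u$. Then
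\begin{equation}\label{veq}
p\cdot\partial_xv+Yv=\chi_0f+G',\qquad\|v\|_{L^2}+\|G'\|_{L^2}\leq C\mathcal M,
\end{equation}
where $Y$ is $-\Gamma_x(p,p)\cdot\partial_p$, cut off outside a neighborhood of $\supp v$.

For $\Lambda\geq1$ and $0<\epsilon\leq1$ define
\[
N^2=\int\frac{\la\xi\ra}{\la\epsilon\xi\ra^2}\la\eta/\Lambda\ra^{-3/2}|\hat v|^2\,d\xi\,d\eta,\qquad
N_f^2=\sum_\nu\int\frac{|\hat f_\nu|^2}{\la\xi\ra\la\epsilon\xi\ra^2}\,d\xi .
\]
Both are finite, since $v\in L^2$ and $f_\nu\in H^{-1}$ by \eqref{moment}. No constant below depends on $\epsilon$, and dependence on $\Lambda$ is indicated.

We first bound $N$. Let $b(\eta)=\nabla(\la\eta\ra-\la\eta\ra^{1/2})$. This is a symbol of order zero with $|b(\eta)|\leq|\eta|$. The tangential and radial eigenvalues of its differential $b'$ are
\[
\la\eta\ra^{-1}-\tfrac12\la\eta\ra^{-3/2},\qquad
\la\eta\ra^{-3}-\tfrac34\la\eta\ra^{-7/2}+\tfrac14\la\eta\ra^{-3/2},
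\]
so $b'\geq\frac14\la\eta\ra^{-3/2}$. Pair \eqref{veq} with $a(D)v$, where
\[
a(\xi,\eta)=\frac{\xi\cdot b(\eta/\Lambda)}{\la(\xi,\eta)\ra\,\la\epsilon(\xi,\eta)\ra^2}.
\]
The first term gives
\[
2\operatorname{Re}\la p\cdot\partial_xv,a(D)v\ra=\int(\xi\cdot\partial_\eta a)|\hat v|^2,\qquad
\xi\cdot\partial_\eta a\geq\frac{|\xi|^2\la\eta/\Lambda\ra^{-3/2}}{4\Lambda\la(\xi,\eta)\ra\la\epsilon(\xi,\eta)\ra^2}-C.
\]
For $|\xi|\geq\max(1,|\eta|)$, the last fraction is at least $c/\Lambda$ times the weight in $N^2$. Elsewhere that weight is at most $C_\Lambda$.

The operator $a(D)$ is a sum of products of an order zero operator on $\R^{2n}$ and an order zero operator in $p$ alone. Apply \eqref{Calderon} to the first factor, and to the second at each fixed $x$. As $Y+Y^*$ is bounded, we get $|\operatorname{Re}\la Yv,a(D)v\ra|\leq C_\Lambda\mathcal M^2$.

Finally, $|a|\leq\Lambda^{-1}|\eta|\la\epsilon\xi\ra^{-2}$, and each $\chi_0p^\nu$ is Schwartz. Hence $|\la\chi_0f,a(D)v\ra|\leq C\Lambda^{-1}N_fN$. Altogether,
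\begin{equation}\label{Nbound}
N^2\leq CN_fN+C_\Lambda\mathcal M^2.
\end{equation}

We next show that for every $\delta>0$ and all sufficiently large $\Lambda$,
\begin{equation}\label{Nfbound}
N_f\leq C\delta N+C_\delta\mathcal M.
\end{equation}
Use \eqref{moment} with test functions in $C_c^\infty(U)$ dual to the monomials $p^\nu$. It then suffices to bound $\|\la D_x\ra^{1/2}\la\epsilon D_x\ra^{-1}u_{\theta_0}\|_{L^2}$ by the right side of \eqref{Nfbound}, for a fixed $\theta_0\in C_c^\infty(U)$.

Apply Lemma~\ref{lmn:dense} with $\omega=\xi/|\xi|$. A pair $(\theta,q)$ which works for one $\omega$ works for nearby ones. So finitely many pairs suffice, and the remainders $r=r(\omega)$ are bounded in $H^1$. For large $\Lambda$ they satisfy $\|\la D_p/\Lambda\ra^{3/4}r\|_{L^2}\leq2\delta$. We have $u_{\kappa q}=0$ by \eqref{gauge}. Since $f_\theta=0$, \eqref{moment} gives $\|\dv_xu_{p\theta}\|_{L^2}\leq C_\delta\mathcal M$. Thus
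\[
|\hat u_{\theta_0}(\xi)|\leq|\xi|^{-1}\sum_\theta\big|\widehat{\dv_xu_{p\theta}}(\xi)\big|
+2\delta\,\|\la\eta/\Lambda\ra^{-3/4}\hat v(\xi,\cdot)\|_{L^2_\eta}.
\]
Using this for $|\xi|\geq1$, and the $L^2$ bound on $u_{\theta_0}$ for $|\xi|\leq1$, proves \eqref{Nfbound}.

Choose $\delta$ small and then $\Lambda$ large. Now \eqref{Nbound} and \eqref{Nfbound} give $N+N_f\leq C\mathcal M$, and we let $\epsilon\to0$.
\end{proof}

\section{The semiclassical foliation model}\label{sec:model}

\subsection{$X$ in the semiclassical foliation scaling}\label{sec:scaling}
Write $x=(x',x_n)$, and put
\[
D_hx=(h^{1/2}x',hx_n),\qquad L_hp=(p',h^{1/2}p_n).
\]
Pull back $h^{1/2}X$ by $(x,p)\mapsto(a+D_hx,L_hp)$, where $a\in\Omega$. The result is a spray $X_{a,h}$ with coefficients
\[
hD_h^{-1}\Gamma_{a+D_hx}(L_hp,L_hp).
\]
Their Lipschitz constants in $x$ are $O(h^{1/2})$. Hence, as $a\to0$ and $h\to0$, the sprays $X_{a,h}$ converge on $\R^n$ to
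\begin{equation}\label{model}
X_Q=p\cdot\partial_x+Q(p')\partial_{p_n},\qquad Q(p')=-\Gamma^n_0\big((p',0),(p',0)\big).
\end{equation}
Here $Q$ is the Hessian of the function $x_n$ at $0$, restricted to the tangent space of its level set. Note that $X_Q$ is divergence free.

\subsection{Ellipticity at fiber infinity}
We first exclude loss of mass to high frequencies. The argument uses microlocal defect measures \cite{Gerard,Tartar}, in the manner of Lebeau \cite{Lebeau}. It applies to any quadratic form $Q$, and the case $Q=0$ will be used in Section~\ref{sec:end}.

\begin{lmn}\label{lmn:infinity}
Let $X_j\to X_Q$ on $\Omega$. Let $u_j$ satisfy \eqref{gauge} and $X_ju_j=f_j+G_j$ as in \eqref{transport}. Suppose that $u_j\rightharpoonup0$ and $G_j\to0$ in $L^2_\loc$, and that $u_j^2\,dx\,dp$ converges vaguely to $\mu$.

Let $\mathcal O\subset\Omega\times\Rd$ be open and invariant under the flow $\Phi_t$ of $X_Q$. If
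\begin{equation}\label{escape}
\liminf_{T\to+\infty}\mu(\Phi_TK)=\liminf_{T\to-\infty}\mu(\Phi_TK)=0
\end{equation}
for every compact $K\subset\mathcal O$, then $\mu(\mathcal O)=0$.
\end{lmn}

\begin{proof}
The coefficients of $f_j$ tend to zero weakly by \eqref{moment}, and are bounded in $H^{-1/2}_\loc$ by Proposition~\ref{prop:average}. So they tend to zero in $H^{-1}_\loc$.

After passing to a subsequence, there is a positive measure $m$ on the cosphere bundle of $\Omega\times\Rd$, projecting to $\mu$, with the following property. For every classical operator $A$ of order zero, with compactly supported kernel and principal symbol $q$, we have $\la Au_j,u_j\ra\to\int q\,dm$.

Take $A=\sum B_iD_{p_i}$, with $B_i$ of order $-1$. Then $A^*$ has the same form up to an operator of order $-1$. Since $f_j$ and $\partial_pf_j$ tend to zero in $H^{-1}_\loc$, both $Af_j$ and $A^*f_j$ tend to zero in $L^2$. We have
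\[
\la[X_j,A]u_j,u_j\ra=-\la u_j,A^*X_ju_j\ra-\la AX_ju_j,u_j\ra-\la(\dv X_j)Au_j,u_j\ra.
\]
To justify this, compose the $B_i$ with mollifiers and pass to the limit, using \eqref{Calderon} on the left side. The right side tends to zero as $j\to\infty$. Also $\|[X_j-X_Q,A]\|\to0$ by \eqref{Calderon}. Therefore
\begin{equation}\label{propagation}
\int Hq\,dm=0\qquad\text{for }q=\sum b_i\eta_i,
\end{equation}
where the $b_i$ are smooth, homogeneous of degree $-1$ in $(\xi,\eta)$, and compactly supported in $(x,p)$. Here $H$ is the Hamiltonian lift of $X_Q$, along which
\[
\dot\xi=0,\qquad\dot\eta_n=-\xi_n,\qquad\dot\eta'=-\xi'-\eta_n\nabla Q(p').
\]

Along an orbit with $(\xi,\eta)\neq0$, the vector $\eta$ vanishes at most once. Indeed, two zeros force first $\eta_n\equiv0$, then $\eta'\equiv0$, and then $\xi=0$. So each point over $\mathcal O$ with $\eta\neq0$ has a forward or a backward half orbit contained in $\{\eta\neq0\}$.

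By \eqref{propagation}, $m$ is invariant under the flow of $H$ in $\{\eta\neq0\}$. Let $K'$ be a compact set of points whose forward half orbits stay there, and let $K\subset\mathcal O$ be its projection. Then $m(K')\leq\mu(\Phi_TK)$ for all $T>0$, so $m(K')=0$ by \eqref{escape}. The backward case is the same. By inner regularity, over $\mathcal O$ the measure $m$ is carried by $\{\eta=0\}$.

Now take $q=\chi(x,p)\,\xi\cdot\eta/|(\xi,\eta)|^2$ with $\chi\in C_c^\infty(\mathcal O)$. At $\eta=0$ we have $Hq=-\chi$, so \eqref{propagation} gives $\int\chi\,d\mu=0$.
\end{proof}

\subsection{Ellipticity at finite points}
The exponential weight enters here. As in \cite{JV}, it moves the normal frequency off the real axis, which leads to a Gaussian integral. Let $\B$ be the unit ball of $\R^n$.

\begin{lmn}\label{lmn:finite}
Let $Q$ be positive definite, and let $u$ be homogeneous of degree $k$. If $X_Qu\in\Pol_{k+1}$ and $\|u\|_{b+\B}\leq Ce^{-b_n}$ for all $b\in\R^n$, then $u\in\Pol_k$.
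\end{lmn}

\begin{proof}
The function $e^{x_n}u$ is tempered in $x$, with values in $L^2(\Sp)$. Let $W(\xi,p)$ be its Fourier transform in $x$. Then $TW\in\Pol_{k+1}$, where
\[
T=i\xi'\cdot p'+(i\xi_n-1)p_n+Q(p')\partial_{p_n}.
\]
On polynomials, $T$ raises the degree in $p_n$ by one and multiplies the leading coefficient by $i\xi_n-1\neq0$. So $\Pol_{k+1}$ is the direct sum of $T\Pol_k$ and the polynomials independent of $p_n$, and the decomposition is smooth in $\xi$. After subtracting from $W$ a distribution in $\xi$ with values in $\Pol_k$, we may assume that $TW=R(\xi,p')$. We must show that $W=0$.

Work in $p'\neq0$, and let
\[
e(\xi,p)=\exp\frac{i(\xi'\cdot p')p_n+\frac12(i\xi_n-1)p_n^2}{Q(p')}.
\]
This is a Gaussian in $p_n$, and it is annihilated by the transpose $T^t$. By homogeneity, $W$ grows at most polynomially in $p_n$ in the $L^2$ sense. It can therefore be tested against functions which are compactly supported in $(\xi,p')$ and Schwartz in $p_n$.

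Testing $TW=R$ against $\vartheta(\xi,p')e$, for arbitrary test functions $\vartheta$, gives $R\int e\,dp_n=0$. The Gaussian integral is smooth and never zero, so $R=0$. Finally, any test function $\vartheta(\xi,p)$ supported in $p'\neq0$ equals $T^t\theta$, where
\[
\theta=-\frac{e}{Q}\int_{-\infty}^{p_n}\frac{\vartheta}{e}
\]
is Schwartz in $p_n$. Thus $W=0$ for $p'\neq0$. As $W$ takes values in $L^2(\Sp)$, it vanishes.
\end{proof}

\subsection{The combined statement}
The two lemmas leave out the directions $p'=0$. These are handled in the next proof, which is where we use $n\geq3$.

\begin{prop}\label{prop:combined}
Let $n\geq3$, let $Q$ be positive definite, and let $X_j\to X_Q$ on $\R^n$. Let $u_j$ satisfy \eqref{gauge} and $X_ju_j=f_j+G_j$ as in \eqref{transport}, with $G_j\to0$ in $L^2_\loc$. If
\begin{equation}\label{weight}
\limsup_{j\to\infty}\|u_j\|_{b+\B}\leq Ce^{-b_n}\qquad\text{for all }b\in\R^n,
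\end{equation}
then $u_j\to0$ in $L^2_\loc$.
\end{prop}

\begin{proof}
We may pass to subsequences. Any weak limit of $u_j$ lies in $\Pol_k$ by Lemma~\ref{lmn:finite}, so it vanishes by \eqref{gauge}. Let $\mu$ be a vague limit of $u_j^2\,dx\,dp$. By \eqref{weight} and homogeneity,
\begin{equation}\label{mubound}
\mu\big((b+\B)\times\{\lambda^{-1}<|p|<\lambda\}\big)\leq C\lambda^Ce^{-2b_n},\qquad\lambda\geq2.
\end{equation}
Let $K\subset\{p'\neq0\}$ be compact and let $|T|$ be large. On $\Phi_TK$ we have $x_n\geq cT^2$, $|x|\leq CT^2$ and $c\leq|p|\leq C|T|$. So \eqref{escape} holds, and by Lemma~\ref{lmn:infinity} the measure $\mu$ is carried by $\{p'=0\}$.

Let $\chi\in C_c^\infty(\R^n\times\Rd)$. Put $\chi_\delta=\chi\,\vartheta(p'/\delta)$, where $\vartheta\in C_c^\infty(\R^{n-1})$ equals $1$ near $0$. By Friedrichs' lemma,
\[
\int u_j^2\dv(\chi_\delta X_j)\,dx\,dp=-2\la f_j+G_j,\chi_\delta u_j\ra.
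\]
The pairing with $f_j$, and the passage to the limit in the mollification, are justified by Proposition~\ref{prop:average}. That proposition also gives, with a fixed cutoff $\chi_0(p)$ and uniformly in $j$,
\[
|\la f_j,\chi_\delta u_j\ra|\leq C\|\chi_0(p)\vartheta(p'/\delta)\|_{H^{3/4}}\leq C\delta^{\frac{n-1}2-\frac34}.
\]
Let $j\to\infty$ and use $X_Q\vartheta(p'/\delta)=0$. We obtain
\[
\Big|\int X_Q\chi\,d\mu\Big|\leq C\delta^{\frac{n-1}2-\frac34}.
\]
The exponent is positive because $n\geq3$. Hence $\mu$ is invariant under the flow of $X_Q$. On $p'=0$ this flow translates $x_n$ at the constant nonzero speed $p_n$. So \eqref{mubound} forces $\mu=0$.
\end{proof}

\section{The nonlinear problem}\label{sec:nonlinear}

\subsection{Unique continuation}
Equal lens data match the geodesics of the two metrics. To a vector $(x,p)$ they assign the position $y$ and the velocity $w$ of the matched geodesic at the same time. Call $x$ \emph{good} if $y(x,\cdot)$ is constant and $w(x,\cdot)$ is linear. We have to show that every point is good.

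\begin{prop}\label{prop:UC}
Let $n\geq3$, let $X$ be a spray on $\Omega$, and let $\hat\Gamma_y$ be a symmetric bilinear map which is bounded and Lipschitz in $y\in\R^n$. Let $y,w:\Omega\times\Rd\to\R^n$ be continuous and homogeneous of degrees $0$ and $1$, with
\begin{equation}\label{system}
Xy-w\in\Pol_1,\qquad Xw+\hat\Gamma_y(w,w)\in\Pol_2.
\end{equation}
Let $\phi\in C^2(\Omega)$ satisfy $d\phi(x_0)\neq0$, and suppose that $X^2\phi(x_0,p)>0$ for all nonzero $p\in\ker d\phi(x_0)$. If every point of $\{\phi>\phi(x_0)\}$ is good, then so is every point near $x_0$.
\end{prop}

\begin{proof}
The good points form a closed set. Let $K$ be the closure of its complement, and suppose that $x_0\in K$.

Take the second order Taylor polynomial of $\phi-\phi(x_0)$ at $x_0$, and subtract a small multiple of $|x-x_0|^2$. Use the result as the last coordinate $x_n$ of a smooth chart centered at $x_0$. After shrinking the chart,
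\begin{equation}\label{Kshape}
K\subset\{x_n\leq-c|x|^2\},
\end{equation}
and the form $Q$ in \eqref{model} is positive definite.

We impose the gauge condition after rescaling the velocities. Write
\[
y(x,L_hp)=\psi_h(x)+z_h(x,p),\qquad w(x,L_hp)=B_h(x)p+\zeta_h(x,p),
\]
where $z_h$ and $\zeta_h$ satisfy \eqref{gauge} with $k=0$ and $k=1$ respectively. All four terms are bounded on $|p|=1$, uniformly in $h\leq1$. Let
\[
u_{a,h}(x,p)=(z_h,\zeta_h)(a+D_hx,p).
\]
We have $B_hp\in\Pol_1$ and $\hat\Gamma_{\psi_h}(B_hp,B_hp)\in\Pol_2$. Moreover, on $|p|=1$,
\[
\big|\hat\Gamma_{\psi_h+z_h}(B_hp+\zeta_h,B_hp+\zeta_h)-\hat\Gamma_{\psi_h}(B_hp,B_hp)\big|\leq C(|z_h|+|\zeta_h|).
\]
By \eqref{system}, each component of $u_{a,h}$ therefore solves \eqref{transport} for the spray $X_{a,h}$, with
\begin{equation}\label{error}
|G|\leq Ch^{1/2}|u_{a,h}|\qquad\text{on }|p|=1.
\end{equation}

Put $m_h(a)=\|u_{a,h}\|_\B$. Let $a_h$ maximize $e^{a_n/h}m_h(a)$ over a fixed small closed ball about $0$. We claim that $a_h\to0$.

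Fix a small $\delta>0$. Since $0\in K$, the pair $(y,w)$ has positive $L^2$ distance from $\Pol_0\times\Pol_1$ over $\{|x|<\delta\}$. The substitution $L_h$ changes this distance by at most a power of $h$. Also, $\{|x|<\delta\}$ is covered by $O(h^{-C})$ sets $a+D_h\B$ with $|a|\leq\delta$. So $m_h(a)\geq c_\delta h^C$ for one such $a$. As $m_h\leq C$ everywhere, it follows that $\liminf_{h\to0}(a_h)_n\geq-\delta$. On the other hand $m_h(a_h)>0$, so $a_h$ is within $h^{1/2}$ of $K$. Since $\delta$ is arbitrary, \eqref{Kshape} proves the claim.

Let $u_h=u_{a_h,h}/m_h(a_h)$. For fixed $b$ and small $h$, maximality gives
\[
\|u_h\|_{b+\B}=\frac{m_h(a_h+D_hb)}{m_h(a_h)}\leq e^{-b_n}.
\]
By \eqref{error} and Section~\ref{sec:scaling}, Proposition~\ref{prop:combined} applies to each component of $u_h$ as $h\to0$. Hence $u_h\to0$ in $L^2_\loc$, which contradicts $\|u_h\|_\B=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
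\begin{proof}
(i) Work in charts at $x_0$, and extend both metrics across the boundary as $C^{1,1}$ metrics. Let $X$ be the spray of $g$, let $\hat\Gamma$ be given by the Christoffel symbols of $\hat g$, and let $\hat\Phi_t$ be the geodesic flow of $\hat g$. Choose a smooth boundary defining function $\phi$ for $M$, negative inside. After replacing it by $e^{C\phi}-1$, we may assume that it is strictly convex near $x_0$.

Let $x\in M$ be near $x_0$, and let $p$ be a unit vector at $x$ with $\pm d\phi(p)\geq0$. The geodesic through $(x,p)$ reaches $\partial M$ at a time $t$ with $0\leq\pm t\leq C|\phi(x)|^{1/2}$, and $t$ depends continuously on $(x,p)$. Define
\begin{equation}\label{match}
(y,w)(x,p)=\hat\Phi_{-t}\,A\,\Phi_t(x,p).
\end{equation}
When $d\phi(p)=0$, the geodesic is a short chord nearly tangent to the boundary. The two choices of sign then give the same result, because the lens data agree. So $y$ and $w$ are continuous, and we extend them homogeneously in $p$. In the interior of $M$ they satisfy
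\begin{equation}\label{geodesic}
Xy=w,\qquad Xw=-\hat\Gamma_y(w,w),\qquad|w|_{\hat g}=|p|_g.
\end{equation}

On $\partial M$ we have $y=x$ and $w=A_xp$. Extend these to $\{\phi>0\}$ as elements of $\Pol_0$ and $\Pol_1$ with Lipschitz coefficients. The resulting functions are continuous, and uniformly Lipschitz along orbits of unit speed. The left sides of \eqref{system} vanish for $\phi<0$ and are polynomials for $\phi>0$, so \eqref{system} holds.

By Proposition~\ref{prop:UC}, $y=\psi(x)$ and $w=B(x)p$ near $x_0$, with $\psi$ and $B$ continuous. Now \eqref{geodesic} says that in $M$,
\[
d\psi=B,\qquad\partial^2\psi=d\psi\,\Gamma-\hat\Gamma_\psi(d\psi,d\psi),\qquad\psi^*\hat g=g.
\]
Thus $\psi$ is a $C^{2,1}$ local isometry. It fixes the boundary, and $d\psi=A$ there. So it maps a neighborhood of $x_0$ in $M$ onto one in $\hat M$.

(ii) Let $\phi$ now be the strictly convex function. Its existence implies that every $g$-geodesic leaves $M$ in both directions. So \eqref{match} defines $(y,w)$ continuously over all of $M$, and either endpoint may be used. By (i), all points near $\partial M$ are good.

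Suppose the closure $K$ of the set of remaining points is nonempty, and let $x_0$ maximize $\phi$ on $K$. As the closure of an open set, $K$ has no isolated points. A critical point of $\phi$ is a strict local minimum, so $d\phi(x_0)\neq0$. Hence $x_0$ is a limit of good points, and is good. In particular $y$ takes values in a single chart for $x$ near $x_0$. Proposition~\ref{prop:UC} then gives $x_0\notin K$, a contradiction.

Therefore $y=\psi(x)$ on $M$, where $\psi:M\to\hat M$ is a $C^{2,1}$ local isometry fixing the boundary. Since the exit times agree, $\psi$ maps the interior to the interior. It is thus a covering map. A boundary point has exactly one preimage, so $\psi$ is a diffeomorphism.
\end{proof}

\section{The Euclidean end}\label{sec:end}

To use the weight $|x|^{1/h}$ at infinity, we must first show that the difference of the two flows decays faster than any power of $|x|$. We do this by a second compactness argument, with the Euclidean spray as the model.

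\subsection{The matched trajectories}
After rescaling time and the potentials we have $E=\frac12$. Let
\[
\Sigma=\{(x,p):|x|>r_0,\ |p|^2=1-2V(x)\},\qquad\Sigma_\pm=\Sigma\cap\{\pm x\cdot p\geq0\}.
\]
On $\Sigma$, Newton's flow is the flow $\Phi_t$ of the spray $X$ with
\[
\Gamma_x(p,p)=\frac{|p|^2\,\nabla V(x)}{1-2V(x)}.
\]
It preserves the Liouville measure on $\Sigma$, which is $(1-2V)^{(n-2)/2}dx$ times surface measure in $p/|p|$. The function $c_*=|p|(1-2V)^{-1/2}$ is a first integral of $X$. We extend any function $u$ on $\Sigma$ as $c_*^{-1}u(x,p/c_*)$. An equation $Xu=f(x)+G$ on $\Sigma$ then becomes \eqref{transport} with $k=-1$, so no gauge condition is needed.

By \eqref{virial}, $X^2|x|^2>0$ on $\Sigma$. Hence $\Sigma_+$ is forward invariant and its orbits escape. Fix a large dyadic $R_0$. For an orbit starting at $(x,p)\in\Sigma_+$ with $|x|\geq R_0$, and for $t\geq0$, integration of Newton's equation gives
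\begin{equation}\label{outgoing}
\begin{gathered}
|x(t)|\geq c(|x|+t),\qquad|p(t)-p_+|\leq C|x(t)|^{-\alpha},\\
|x(t)\wedge p(t)-x\wedge p|\leq1.
\end{gathered}
\end{equation}
The $\hat V$-trajectory with the same outgoing asymptote is $x(t)+z(t)$, where
\[
z(t)=\int_t^\infty(s-t)\big(\nabla V(x(s))-\nabla\hat V(x(s)+z(s))\big)\,ds.
\]
This equation is solved by contraction on $\sup|z|\leq1$, with continuous dependence on $(x,p)$.

Using the two flows, we define $(z,\zeta)=(z(0),\dot z(0))$ as a continuous function on all of $\Sigma_+$. We define it on $\Sigma_-$ in the same way, with the incoming asymptote. The two definitions agree at $x\cdot p=0$ because $S_{V,E}=S_{\hat V,E}$. Under $p\mapsto-p$, the function $z$ is even and $\zeta$ is odd, so it suffices to estimate them on $\Sigma_+$. For each $r_1>r_0$ they are bounded on $|x|\geq r_1$, and there
\begin{equation}\label{Newton}
Xz=\zeta,\qquad X\zeta=f+G,\qquad f=\nabla V-\nabla\hat V,\qquad|G|\leq C|x|^{-\alpha-2}|z|.
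\end{equation}

On $\Sigma_+\cap\{|x|\geq R_0\}$ put
\[
\zeta^0=-\int_0^\infty f(x(t))\,dt,\qquad Z=\int_0^\infty|\zeta^0\circ\Phi_t|\,dt.
\]
Integrating \eqref{Newton} from infinity gives
\[
\sup_{t\geq0}|z(t)|\leq Z+C|x|^{-\alpha}\sup_{t\geq0}|z(t)|.
\]
Since $R_0$ is large, it follows that
\begin{equation}\label{Zbound}
|z|\leq2Z,\qquad|\zeta-\zeta^0|+|x||G|\leq C|x|^{-\alpha-1}Z.
\end{equation}

\subsection{The estimate on tubes}
Below, $R$ and $S$ are powers of $2$. For $R\geq R_0$ and $1\leq\rho\leq R$ let
\[
\mathcal A(\rho,R)=\{(x,p)\in\Sigma_+:R\leq|x|\leq2R,\ |x\wedge p|\leq4\rho\}.
\]
Its measure is comparable to $R\rho^{n-1}$. Write $[u]_{\rho,R}$ for the root mean square of $u$ on this set. For $\rho=R$ the condition on $x\wedge p$ is vacuous, and we write $[u]_R$.

Fix $\chi\in C_c^\infty(\{\frac12<|x|<2\})$ with $\sum_{S\geq1}\chi(x/S)=1$ for $|x|\geq1$. Set
\[
F(S)=S\,\|\chi\,f(S\,\cdot)\|_{H^{-1/2}}.
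\]

\begin{lmn}\label{lmn:tube}
We have $[\zeta^0]_{\rho,R}\leq C\sum_{S\geq R}(S/\rho)^{3/4}F(S)$.
\end{lmn}

\begin{proof}
We argue by duality. Let $\omega$ be a bounded function supported in $\mathcal A(\rho,R)$, and let $v=\int_0^\infty\omega\circ\Phi_{-t}\,dt$. Then $Xv=\omega$, and $v$ is supported on the forward orbits of $\supp\omega$. With respect to Liouville measure,
\[
\la\zeta^0,\omega\ra=-\sum_{S\geq R}\la\chi(\cdot/S)f,v\ra.
\]

Fix $S$ and put $\delta=\rho/S$. Choose a maximal $\delta$-separated set $\{e_i\}$ in $\Sp$. Split $\omega=\sum\omega_i$ into disjointly supported pieces, according to which $e_i$ is nearest to $p_+$. Let $v=\sum v_i$ be the corresponding splitting.

An outgoing orbit spends time $O(R)$ in $\supp\omega$ and time $O(S)$ in $\{|x|\leq4S\}$. By Cauchy--Schwarz along orbits, the $L^2$ norm of $v_i$ on $\{|x|\leq4S\}$ is at most $C(RS)^{1/2}\|\omega_i\|$. Let $\tilde v_i(x,p)=v_i(Sx,p)$, and let $\tilde X$ be the spray with coefficients $S\Gamma_{Sx}$. These coefficients are bounded in $W^{1,\infty}$ near $K=\{\frac14\leq|x|\leq4\}$, uniformly in $S$. Moreover,
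\[
\|\tilde v_i\|_K+\|\tilde X\tilde v_i\|_K\leq CS^{-n/2}(RS)^{1/2}\|\omega_i\|,
\]
where we used that $\tilde X\tilde v_i$ vanishes over $K$ unless $R$ and $S$ are comparable.

By \eqref{outgoing} and $S^{-\alpha}\leq\delta$, both $p/|p|$ and $x/|x|$ are within $C\delta$ of $e_i$ on the support of $\tilde v_i$ over $K$. Let $I_i(x)$ be the integral of $\tilde v_i$ over the fiber of the energy shell, multiplied by a cutoff supported inside $K$ and equal to $1$ on $\supp\chi$. Up to a uniformly Lipschitz factor in $x$, it equals $(\tilde v_i)_{\theta_i}$, where $\theta_i$ is a cutoff to a cone of aperture $C\delta$ about $e_i$ in the annulus $U$. We have $\|\theta_i\|_{H^{3/4}}\leq C\delta^{\frac{n-1}2-\frac34}$, so Proposition~\ref{prop:average} gives
\[
\|I_i\|_{H^{1/2}}\leq C\delta^{\frac{n-1}2-\frac34}S^{-n/2}(RS)^{1/2}\|\omega_i\|.
\]

The supports of the $I_i$ have bounded overlap. The double integral formula for the $H^{1/2}$ norm therefore gives $\|\sum I_i\|^2_{H^{1/2}}\leq C\sum\|I_i\|_{H^{1/2}}^2$. Hence
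\[
|\la\chi(\cdot/S)f,v\ra|\leq S^{n-1}F(S)\Big\|\sum I_i\Big\|_{H^{1/2}}
\leq C\delta^{-3/4}F(S)(R\rho^{n-1})^{1/2}\|\omega\|.
\]
Summing over $S$ proves the lemma.
\end{proof}

\subsection{Rapid decay}

\begin{prop}\label{prop:decay}
For every $s$, we have $[z]_R+[\zeta]_R=O(R^{-s})$.
\end{prop}

\begin{proof}
By \eqref{Zbound} and Lemma~\ref{lmn:tube}, it suffices to show, for arbitrarily large $s$, that
\begin{equation}\label{induction}
F(R)+R^{-1}[Z]_R=O(R^{-s}).
\end{equation}
This holds for $s=\alpha$ by \eqref{short}. We assume it for some $s\geq\alpha$ and prove it for $s+1$.

It is enough to show that $F(R)=O(R^{-s-1})$. Indeed, by \eqref{outgoing} and Cauchy--Schwarz along orbits,
\[
[Z]_R\leq C\sum_{S\geq R}S\,[\zeta^0]_{\min(2R,S),S}.
\]
Given the bound on $F$, Lemma~\ref{lmn:tube} bounds this by $C\sum_{S\geq R}(S/R)^{3/4}S^{-s}$. This is $O(R^{-s})$, as $s>1$.

Suppose then that $R^{s+1}F(R)$ is unbounded. Fix $\beta\in(1,\alpha)$, and let $R_j$ maximize
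\[
R^\beta\min(R,j)^{s+1-\beta}F(R)
\]
over dyadic $R\geq1$. The maximum exists since $F(R)=O(R^{-\alpha})$, and it tends to infinity with $j$. So $R_j\to\infty$ and, for large $j$,
\begin{equation}\label{select}
F(R_j)\geq R_j^{-s-1},\qquad F(\lambda R_j)\leq\max(\lambda^{-\beta},\lambda^{-s-1})F(R_j)
\end{equation}
for all dyadic $\lambda\geq1/R_j$. Put
\[
u_j=\frac{\zeta(R_jx,p)}{F(R_j)},\qquad f_j=\frac{R_jf(R_jx)}{F(R_j)},\qquad G_j=\frac{R_jG(R_jx,p)}{F(R_j)}.
\]
Then $X_ju_j=f_j+G_j$ and $\|\chi f_j\|_{H^{-1/2}}=1$. By \eqref{short}, the rescaled sprays $X_j$ converge on $\Omega=\Rd$ to $X_0=p\cdot\partial_x$. From now on in this proof, $\Phi_t$ denotes the flow of $X_0$.

By \eqref{Zbound}, \eqref{induction} and \eqref{select}, both $G_j$ and the contribution of $\zeta-\zeta^0$ to $u_j$ are $O(R_j^{1-\alpha})$ in $L^2_\loc$. The contribution of $\zeta^0$ is controlled by Lemma~\ref{lmn:tube} and \eqref{select}. Thus $u_j$ is bounded in $L^2_\loc$. Along a subsequence, $u_j\rightharpoonup u$, $f_j\rightharpoonup f_\infty$ and $u_j^2\,dx\,dp\to\mu$. For $\lambda>0$ and $0<\rho\leq\lambda$, the same two estimates give
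\begin{equation}\label{tubemass}
\begin{aligned}
&\mu\{\lambda<|x|<2\lambda,\ |x\wedge p|<\rho,\ 1<|p|<2\}\\
&\qquad\leq C\lambda\rho^{n-1}(\lambda/\rho)^{3/2}\max(\lambda^{-2\beta},\lambda^{-2s-2}).
\end{aligned}
\end{equation}
By homogeneity, a bound of the same form holds for any compact range of $|p|$ in $(0,\infty)$.

Letting $\rho\to0$, and using $n\geq3$, we see that $\mu$ is carried by
\[
\mathcal O=\{x\wedge p\neq0\}.
\]
Let $K\subset\mathcal O$ be compact. Each point belongs to $\Phi_TK$ only for $T$ in an interval of bounded length. So for large $\lambda$, \eqref{tubemass} gives
\[
\frac1\lambda\int_{\lambda<|T|<2\lambda}\mu(\Phi_TK)\,dT\leq C\lambda^{3/2-2\beta}.
\]
Hence \eqref{escape} holds for $\mu$. It also holds for the smaller measure $u^2\,dx\,dp$.

We claim that $u=0$. We have $p\cdot\partial_xu=f_\infty(x)$, and the form of this equation is preserved by linear changes of variables. For a test function $\vartheta$ on $GL(n,\R)$, put
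\[
u^\sharp(x,p)=\int u(Lx,Lp)\vartheta(L)\,dL,\qquad f^\sharp(x)=\int f_\infty(Lx)\vartheta(L)\,dL.
\]
Then $p\cdot\partial_xu^\sharp=f^\sharp$, and $(u^\sharp)^2\,dx\,dp$ satisfies \eqref{escape}. The value $f^\sharp(x)$ is the pairing of $f_\infty$ with a bump function at scale $|x|$. So $f^\sharp$ is smooth on $\Rd$, and \eqref{select} gives $f^\sharp=O(|x|^{-1-\beta})$ at infinity.

Integrating the equation along the flow shows that $f^\sharp$ has integral zero over every line missing the origin. Since $\beta>1$, the function $f^\sharp$ is integrable on every 2-plane missing the origin. It vanishes on such a plane, by the injectivity of the planar Radon transform on $L^1$. These planes cover $\Rd$ because $n\geq3$. As $\vartheta$ is arbitrary, $f_\infty=0$. So $u$ is invariant under the flow, and \eqref{escape} gives $u=0$.

Lemma~\ref{lmn:infinity} now shows that $\mu=0$, that is, $u_j\to0$ in $L^2_\loc$. By Proposition~\ref{prop:average}, $\|\chi f_j\|_{H^{-1/2}}\to0$. This is a contradiction.
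\end{proof}

\subsection{Proof of Theorem~\ref{thm:Newton}}
\begin{proof}
Let $u=(z/|x|,\zeta)$. Suppose that $u$ does not vanish identically on $\{|x|>r_2\}$, for some $r_2>r_0$. Fix $r_1\in(r_0,r_2)$. By \eqref{Newton}, on $\Sigma\cap\{|x|\geq r_1\}$,
\begin{equation}\label{scaled}
|Xu-(0,f)|\leq C|u|/|x|.
\end{equation}

Near the point $e_n=(0,\dots,0,1)$ use the coordinates $(x'/|x|,\log|x|)$. For $|a|\geq r_1$, transport this chart to $a$ by a rotation and a dilation, and measure time in units of $|a|$. In the resulting charts the sprays have coefficients bounded in $W^{1,\infty}$ near the origin, uniformly in $a$. The form in \eqref{model} is
\[
Q_a(p')=\Big(1-\frac{a\cdot\nabla V(a)}{1-2V(a)}\Big)|p'|^2,
\]
which is uniformly positive definite by \eqref{virial} and \eqref{short}.

Let $u_{a,h}$ be the homogeneous extension of $u$, written in the chart at $a$ and pulled back by $(x,p)\mapsto(D_hx,L_hp)$. Put $m_h(a)=\|u_{a,h}\|_\B$. By \eqref{scaled}, the components of $u_{a,h}$ solve \eqref{transport} for the rescaled spray, with $k=-1$ and with the bound \eqref{error}.

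For fixed $h$, Proposition~\ref{prop:decay} shows that $|a|^{1/h}m_h(a)$ is bounded on $|a|\geq r_1$. Choose $a_h$ at which it is at least half of its supremum. We have $m_h\leq Ch^{-1/2}$ everywhere. As in the proof of Proposition~\ref{prop:UC}, we also have $m_h(a)\geq ch^C$ for some $a$ with $|a|\geq r_2$. Therefore $\liminf_{h\to0}|a_h|\geq r_2>r_1$.

Fix $b\in\R^n$. The transition maps between our charts translate the last coordinate and act on the others by a rotation of the sphere. So, for small $h$, the set $b+\B$ in the rescaled chart at $a_h$ is covered by boundedly many unit balls of rescaled charts, with comparable norms. Their centers $a$ satisfy
\[
\big|\log(|a|/|a_h|)-hb_n\big|\leq h.
\]
The choice of $a_h$ then shows that $u_h=u_{a_h,h}/m_h(a_h)$ satisfies \eqref{weight}, with $C$ independent of $b$.

Along a sequence $h\to0$, the forms $Q_{a_h}$ converge to a positive definite form $Q$, and the rescaled sprays converge to $X_Q$. Proposition~\ref{prop:combined} gives $u_h\to0$ in $L^2_\loc$, which contradicts $\|u_h\|_\B=1$.

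Thus $z=\zeta=0$ on $\Sigma$, and \eqref{Newton} gives $\nabla V=\nabla\hat V$ for $|x|>r_0$. Both potentials tend to zero at infinity, so they agree there. The last assertion of the theorem follows because \eqref{virial} holds with $r_0$ large for every $E>0$, and with $r_0=0$ under the stated bound on $E$.
\end{proof}

\end{document}
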